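\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}[thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ad}{\operatorname{ad}^0}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\rb}{\overline{\rho}}
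\newcommand{\Bb}{\overline{B}}
\newcommand{\half}{\tfrac12}

\title{Non-vanishing of Central Values of Odd Symmetric Power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every odd $m$ there are infinitely many non-CM newforms $f$ with trivial character such that $L(\frac12,\Sym^m f)\neq0$. Such forms exist in each even weight $k\ge4$, and there the non-vanishing can be arranged for all odd $m$ up to a given bound at once. They also exist in each squarefree level $N>1$, and in level one if $m\equiv7\pmod 8$. We add auxiliary primes to the level until the Bloch-Kato Selmer group of the symmetric power vanishes, and apply a theorem of Skinner and Urban. We then remove the auxiliary primes by interpolating periods of automorphic forms on a definite unitary group along the eigencurve.
\end{abstract}

\maketitle
\tableofcontents

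\section{Introduction}

Let $f$ be a holomorphic newform with trivial character and without complex multiplication. Its symmetric power $L$-functions $L(s,\Sym^m f)$ were first studied for their bearing on the conjectures of Ramanujan and Sato-Tate. By the work of Newton and Thorne \cite{NT21a,NT21b} they are now known to be entire and to satisfy a functional equation relating $s$ and $1-s$. When $m$ is odd the centre $s=\frac12$ is a critical point, and the Bloch-Kato conjecture \cite{BK90} predicts that the order of vanishing there is the dimension of a Selmer group. One expects the central value to be non-zero for most $f$ for which the sign of the functional equation is $+1$.

For $m=1$ this is known for a positive proportion of forms \cite{IS00}. For $m=3$ even the existence of infinitely many non-zero values is recent. Hoffstein, Jung and Lee \cite{HJL} proved it for Maass forms over $\Q(\sqrt{-3})$ using the cubic theta function, and Cai, Fan and She \cite{CFS} obtained related results from the same period. Huang and S\"odergren \cite{HS} have now evaluated a first moment of symmetric cube $L$-functions and deduced quantitative non-vanishing for Maass forms. For $m\ge5$ the conductor is very large compared with the size of the family. To our knowledge it was not known for any such $m$ that infinitely many central values are non-zero, nor for all odd $m$ that a single one is. The $p$-adic methods of \cite{DJR20} give non-vanishing at ordinary primes after a twist by characters of large $p$-power conductor, but such twists are no longer self-dual.

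In this paper we settle the existence question for all odd $m$. Our first result concerns a fixed weight.

\begin{theorem}[See Corollary \ref{cor:A}]\label{A}
Let $k\ge4$ be even and let $M\ge1$. There are an integer $N_1$ and a set of primes $q$ of positive density such that, for each $q$ in this set, some non-CM newform $g$ of weight $k$ on $\Gamma_0(N_1q)$ satisfies
$$L(\half,\Sym^m g)\neq0\qquad\text{for every odd } m\le M.$$
If non-vanishing is required for only one odd $m$, then $N_1$ can be taken squarefree.
\end{theorem}

The proof starts from any suitable newform and a large prime $p$. We raise the level at primes chosen by the Chebotarev density theorem until the mod $p$ Selmer groups of the symmetric powers vanish over an imaginary quadratic field. A theorem of Skinner and Urban \cite{SU06}, recalled in \S3.1, then shows that the central values are non-zero. For $m=1$ this way of lowering Selmer ranks is due to Bertolini-Darmon \cite{BD05} and Gross-Parson \cite{GP12}, and W.~Zhang \cite{Zha14} combined it with a converse theorem in rank zero.

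This argument gives no control over $N_1$. Our second result prescribes the level and lets the weight vary.

\begin{theorem}[See Theorem \ref{thm:B}]\label{B}
Let $m\ge3$ be odd and let $N$ be squarefree. If $N=1$, suppose that $m\equiv7\pmod8$. Then there is an infinite arithmetic progression of weights $k$ such that, for each $k$ in it, some newform $g$ of weight $k$ on $\Gamma_0(N)$ satisfies $L(\frac12,\Sym^m g)\neq0$.
\end{theorem}

Newforms of squarefree level and trivial character never have complex multiplication. In level one some condition on $m$ is necessary, since the sign is $-1$ for every form when $m\equiv3\pmod 8$. We do not treat level one for $m\equiv1\pmod4$, and Theorem \ref{A} does not include weight two.

To prove Theorem \ref{B} we remove each auxiliary prime $q$ by moving along the $q$-adic eigencurve. Primes are removed from the level in a similar manner in \cite{KW09} and \cite{NT21a}, where the property being propagated is automorphy. Two difficulties arise when one propagates non-vanishing. First, the Steinberg primes used for Theorem \ref{A} change the sign of the functional equation, so they cannot be removed one at a time. In \S4 we use principal series primes instead. The Selmer condition at such a prime depends on the lift and not only on the residual representation. Following an idea of Khare, Larsen and Ramakrishna \cite{KR03,KLR05}, we add one more prime whose only purpose is to force the behaviour of the lift at the others. Second, we have no control over the $q$-adic slope of the resulting form, so constructions of $q$-adic $L$-functions that require small slope do not apply. In \S5 we detect the central value by a period on a definite unitary group, and we interpolate that period directly.

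Besides \cite{NT21a,NT21b} and \cite{SU06}, the main results we quote are the endoscopic classification for unitary groups, the Rallis inner product formula and the standard theory of eigenvarieties.

\section{Notation}

A \emph{newform} is a normalized cuspidal newform of even weight on some $\Gamma_0(N)$. We write $\pi_f$ for the associated representation of $\mathrm{PGL}_2(\A)$. The letter $m$ always denotes an odd positive integer, and we put $n=m+1=2r$. If $f$ is non-CM, then $\Sym^m\pi_f$ is a cuspidal representation of $\GL_n(\A)$ \cite{NT21a,NT21b}, and it is tempered at every place by Deligne's bound.

We let $K$ be an imaginary quadratic field, with discriminant $D$ and quadratic character $\eta$. The letter $\chi$ denotes $1$ or $\eta$. We write $w_{m,\chi}(f)$ for the root number of $\Sym^m\pi_f\otimes\chi$ and put
$$L_K(s,\Sym^mf)=L(s,\Sym^mf)\,L(s,\Sym^mf\otimes\eta).$$
We will use the following standard values of the local factors of $w_{m,\chi}(f)$.
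\begin{itemize}
\item At infinity the factor is $i^{\,r^2(k-1)+r}$, where $k$ is the weight.
\item If $\pi_{f,\ell}=\Ind(\mu,\mu^{-1})$ is a principal series, the factor is $(\mu\chi_\ell)(-1)^r$.
\item If $\pi_{f,\ell}=\mathrm{St}\otimes\nu$ with $\nu$ and $\chi_\ell$ unramified, the factor is $-\nu(\ell)\chi(\ell)$. The conductor of $\Sym^m\pi_{f,\ell}$ is then $\ell^m$.
\end{itemize}
If the level of $f$ is prime to $D$ and $C_m$ is the conductor of $\Sym^m\pi_f$, then
\begin{equation}\label{eq:twist}
w_{m,\eta}(f)=(-1)^r\eta(C_m)\,w_{m,1}(f).
\end{equation}

For each prime $p$ we fix an isomorphism $\mathbb C\simeq\overline\Q_p$. We write $\Gamma_F$ for the absolute Galois group of a field $F$, $I_\ell\subset\Gamma_{\Q_\ell}$ for inertia, and $\Fr_\ell$ for an arithmetic Frobenius. The cyclotomic character $\kappa$ has Hodge-Tate weight $1$. We normalize the $p$-adic representation $\rho_f:\Gamma_\Q\to\GL_2(\mathcal O)$ to have determinant $\kappa$, and we set
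$$T_{m,\chi}(f)=\Sym^m\rho_f\otimes\kappa^{1-r}\chi .$$
The representation $T_{m,\chi}(f)[1/p]$ is symplectic with multiplier $\kappa$. Its Hodge-Tate weights are $\frac12(1+j(k-1))$ for odd $j$ with $|j|\le m$. Temperedness, local duality and the Euler characteristic formula give
\begin{equation}\label{eq:acyclic}
H^i(\Q_\ell,T_{m,\chi}(f)[1/p])=0\qquad\text{for all } i \text{ and all }\ell\ne p.
\end{equation}

\section{Annihilating the Selmer groups}

\subsection{The theorem of Skinner and Urban}

We use the following case of the main result of \cite{SU06}. See also \cite[Theorem 1.2]{Wan}.

\begin{thm}[Skinner-Urban]\label{thm:SU}
Let $p$ be an odd prime split in $K$. Let $\pi$ be a cuspidal representation of the quasi-split unitary group $\mathrm U(r,r)$ of $K/\Q$ which is unramified at $p$ and is a holomorphic discrete series at infinity. Let $R$ be its $p$-adic Galois representation, normalized so that $R^c\simeq R^\vee(1)$ and $L(R,s)=L(s+\frac12,\pi)$. Suppose that $R$ is residually absolutely irreducible, and that at each place above $p$ it has $r$ Hodge-Tate weights $\ge2$ and $r$ Hodge-Tate weights $\le-1$. If $L(\frac12,\pi)=0$, then $H^1_f(K,R)\neq0$.
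\end{thm}

In \cite{SU06} the existence of Galois representations for holomorphic forms on unitary groups is assumed. It has since been proved, together with local-global compatibility \cite{Ski12,Car12}.

\subsection{The local conditions}

For the rest of this section we fix a non-CM newform $f$ of weight $k\ge4$ and level $N$, a field $K$ with $(D,N)=1$, and an integer $M\ge 1$. We consider only $m\le M$. Let $p$ be a prime that splits completely in $K$ and in the Hecke field of $f$, so that $\rho_f$ takes values in $\GL_2(\Z_p)$. We write $\rb$ and $W_{m,\chi}$ for the reductions of $\rho_f$ and $T_{m,\chi}(f)$ modulo $p$.

\begin{lem}\label{lem:p}
If $p$ is large enough, the following hold.
\begin{enumerate}[(a)]
\item $p>(M+1)^2k$, and $p$ divides neither $ND$ nor the order of $(\Z/N)^\times$.
\item The map $(\rb,\eta):\Gamma_\Q\to\GL_2(\F_p)\times\{\pm1\}$ is surjective.
\item No newform of weight $k$ and level dividing $N$, other than $f$, has residual representation $\rb$.
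\item $H^0(\Q_\ell,W_{m,\chi})=0$ for $\ell\mid ND$, and $H^0(\Q_\ell,\ad\rb(1))=0$ for $\ell\mid N$. If $\pi_{f,\ell}$ is square-integrable, then also $H^0(\Q_\ell,\ad\rb)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (c) exclude finitely many primes. By \cite{Rib85} the image of $\rb$ contains $\mathrm{SL}_2(\F_p)$ for large $p$. Its determinant is surjective, and $K$ is ramified at a prime where $\rb$ is not. This gives (b).

For (d) we argue as in \cite{Wes04}. Let $T$ be one of $T_{m,\chi}(f)$, $\ad\rho_f(1)$ and $\ad\rho_f$. We claim that $(T/p)^{I_\ell}=T^{I_\ell}/p$ for large $p$. If $\pi_{f,\ell}$ is not special, this holds because $I_\ell$ acts through a finite group of order independent of $p$. If $\pi_{f,\ell}$ is special, then $\rb(I_\ell)$ contains a non-trivial unipotent element for large $p$. Otherwise level lowering \cite{Dia95} would make a fixed quadratic twist of $f$ congruent, for infinitely many $p$, to one of finitely many newforms of level prime to $\ell$. This unipotent element has a single Jordan block on $T/p$, and $I_\ell$ acts on its fixed line through a character of order at most two. The claim follows.

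The Frobenius eigenvalues on $T^{I_\ell}$ are algebraic numbers independent of $p$. In the three cases they differ from $1$, because $L_\ell(s,\Sym^m f\otimes\chi)$ is regular at $\frac12$, and $L_\ell(s,\Sym^2f)$ is regular at $1$, and also at $0$ when $\pi_{f,\ell}$ is square-integrable. Hence they differ from $1$ modulo $p$ for large $p$.
\end{proof}

We fix such a prime $p$.

\begin{lem}\label{lem:rigid}
Let $g$ be a newform with residual representation $\rb$, and let $\ell\mid N$. If $\pi_{f,\ell}$ is square-integrable, then $\pi_{g,\ell}\simeq\pi_{f,\ell}$. Otherwise both are principal series with the same inertial type. In particular $f$ and $g$ have the same conductor and the same local factors of $w_{m,\chi}$ at $\ell$.
\end{lem}

\begin{proof}
By (d) and local duality $H^2(\Q_\ell,\ad\rb)=0$, so $h^1(\Q_\ell,\ad\rb)=h^0(\Q_\ell,\ad\rb)$. In the square-integrable case this number is zero, and the lift with determinant $\kappa$ is unique. In the other case every class in $H^1$ is unramified. The minimally ramified deformation condition is smooth and has the full tangent space, so every lift with determinant $\kappa$ is minimally ramified.
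\end{proof}

Let $W=W_{m,\chi}$. The local Tate pairing on $H^1(\Q_v,W)$ is symmetric, and we call a subspace \emph{Lagrangian} if it is its own annihilator. For $\ell\ne p$ let $L_\ell$ be the subspace of unramified classes. By (d) the whole group $H^1(\Q_v,W)$ is zero for $v\mid ND\infty$. Let $L_p$ be the subspace of Fontaine-Laffaille extensions, which is defined because $m(k-1)\le p-2$. It is the image of $H^1_f(\Q_p,T_{m,\chi}(f))$ and is Lagrangian \cite[Proposition 3.8 and Lemma 4.5]{BK90}.

Given a finite set $Q$ of primes not dividing $NDp$ and Lagrangians $L_q'$ for $q\in Q$, we write $\Sel(W,(L_q'))$ for the Selmer group with conditions $L'_q$ at $Q$ and $L_v$ elsewhere. For empty $Q$ we write $\Sel(W)$. We will use the following consequence of Poitou-Tate duality (compare \cite[\S1]{MR07}).
\begin{itemize}
\item[(PT)] If all local conditions are Lagrangian and those at a finite set $Q$ are dropped, then the image of the resulting Selmer group in $\bigoplus_{q\in Q}H^1(\Q_q,W)$ is Lagrangian.
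\end{itemize}

\begin{prop}\label{prop:crit}
Let $g$ be a newform of weight $k$ with residual representation $\rb$, whose level is divisible only by primes that divide $N$ or lie in $Q$. Let $\F$ be the residue field of the coefficient ring of $\rho_g$. Fix $m$. Suppose that for each $\chi$ there are Lagrangians $L'_q$, $q\in Q$, such that
\begin{itemize}
\item the image of $H^1(\Q_q,T_{m,\chi}(g))$ in $H^1(\Q_q,W_{m,\chi})\otimes\F$ lies in $L_q'\otimes\F$; and
\item $\Sel(W_{m,\chi},(L'_q))=0$.
\end{itemize}
Then $g$ is non-CM and $L_K(\frac12,\Sym^mg)\ne0$.
\end{prop}

\begin{proof}
Put $T=T_{m,\chi}(g)$. The preimage $H^1_f(\Q,T)$ of $H^1_f(\Q,T[1/p])$ is finitely generated and saturated in $H^1(\Q,T)$. Hence $H^1_f(\Q,T)\otimes\F$ injects into $H^1(\Q,W_{m,\chi})\otimes\F$. Its image satisfies the local conditions at $Q$ by assumption, and at $p$ because the reduction of a crystalline extension is Fontaine-Laffaille. The other conditions hold trivially. So $H^1_f(\Q,T[1/p])=0$ for both $\chi$, that is, $H^1_f(K,R)=0$ for $R=T_{m,1}(g)[1/p]$.

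By (b) the form $g$ is non-CM and $R|_{\Gamma_K}$ is residually absolutely irreducible. The base change of $\Sym^m\pi_g$ to $K$ is therefore cuspidal. It is conjugate symplectic, so by \cite{Mok15} it descends to a cuspidal representation of $\mathrm U(r,r)$ whose archimedean component is any chosen member of the discrete series packet. We choose the holomorphic one. The condition on Hodge-Tate weights in Theorem \ref{thm:SU} holds since $k\ge4$, and that theorem gives the result.
\end{proof}

\subsection{Raising the level at Steinberg primes}

\begin{defn}
A prime $q\nmid NDp$ is \emph{admissible} if it is a primitive root modulo $p$ and $\rb(\Fr_q)$ is conjugate to $\nu_q\diag(q,1)$ for a sign $\nu_q$. It is \emph{active} for $\chi$ if $\nu_q\chi(q)=1$.
\end{defn}

By (b) an admissible prime can be chosen active for either character, for both, or for neither. The eigenvalues of $\Fr_q$ on $W_{m,\chi}$ are $\nu_q\chi(q)q^i$ for $1-r\le i\le r$. If $q$ is not active for $\chi$, none of them equals $1$ or $q$, and $H^1(\Q_q,W_{m,\chi})=0$. If $q$ is active, then
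$$H^1(\Q_q,W_{m,\chi})=H^1(\Q_q,\F_p)\oplus H^1(\Q_q,\F_p(1)).$$
This is a hyperbolic plane whose only Lagrangians are the two summands. The first is $L_q$, and we call the second $L_q^{\mathrm{St}}$. We put $L_q^{\mathrm{St}}=0$ in the inactive case. For a finite set $Q$ of admissible primes let
$$s_{m,\chi}(Q)=\dim\Sel(W_{m,\chi},(L_q^{\mathrm{St}})_{q\in Q}).$$

\begin{lem}\label{lem:step}
Let $q\notin Q$ be admissible. If $q$ is not active for $\chi$, then adding it to $Q$ does not change $s_{m,\chi}$. If it is active, then $s_{m,\chi}$ decreases by one when some class in the Selmer group for $Q$ is non-zero at $q$, and increases by one otherwise.
\end{lem}

\begin{proof}
The first claim is clear. In the active case drop the condition at $q$. By (PT) the image of the resulting group is $L_q$ or $L_q^{\mathrm{St}}$. It is $L_q$ exactly when some class of the old Selmer group is non-zero at $q$. The two possibilities give the two outcomes.
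\end{proof}

\begin{lem}\label{lem:raise}
For each finite set $Q$ of admissible primes there is a newform $g_Q$ of weight $k$ and level $N\prod_{q\in Q}q$ with residual representation $\rb$. It has the following properties.
\begin{enumerate}
\item $w_{m,\chi}(g_Q)=(-1)^{a}w_{m,\chi}(f)$, where $a$ is the number of primes in $Q$ active for $\chi$.
\item If $s_{m,1}(Q)=s_{m,\eta}(Q)=0$, then $L_K(\frac12,\Sym^mg_Q)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $p>k+1$, the theorem of Diamond and Taylor \cite[Theorem A]{DT94} gives a form of weight $k$ with residual representation $\rb$ that is new of level $d\prod_{q\in Q}q$ for some $d\mid N$. Its character has $p$-power order, so it is trivial by (a) and because $q\not\equiv1\pmod p$. Lemma \ref{lem:rigid} shows that $d=N$. The component at $q$ is the unramified twist of $\mathrm{St}$ with sign $\nu_q$. Now (1) follows from Lemma \ref{lem:rigid} and the local factors listed in \S2.

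For (2) we check the first condition of Proposition \ref{prop:crit} at an active prime $q$. As a $\Gamma_{\Q_q}$-module, $T=T_{m,\chi}(g_Q)$ has a filtration with successive quotients $\kappa^r,\dots,\kappa^{1-r}$, the first being a submodule. Let $T^+$ be the step with quotients $\kappa^r,\dots,\kappa$. The modules $\mathcal O(i)$ with $1-r\le i<0$ have no cohomology, so $H^1(\Q_q,T/T^+)=H^1(\Q_q,\mathcal O)$ is torsion-free. By \eqref{eq:acyclic} the group $H^1(\Q_q,T)$ is torsion. It therefore comes from $H^1(\Q_q,T^+)$, whose reduction lies in $L_q^{\mathrm{St}}\otimes\F$.
\end{proof}

\begin{prop}\label{prop:parity}
We have $(-1)^{\dim\Sel(W_{m,\chi})}=w_{m,\chi}(f)$.
\end{prop}

\begin{proof}
Fix $m$. By Lemma \ref{lem:cheb} a non-zero class in $H^1(\Q,W_{m,\chi})$ is non-zero at infinitely many admissible primes that are active for $\chi$ alone. By Lemma \ref{lem:step} we can therefore find $Q$ with $s_{m,1}(Q)=s_{m,\eta}(Q)=0$. Lemma \ref{lem:raise}(2) gives $w_{m,\chi}(g_Q)=1$ for both $\chi$. Each prime active for $\chi$ changes both the root number and the parity of $s_{m,\chi}$, and the other primes change neither.
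\end{proof}

\begin{thm}\label{thm:A}
Let $\mathcal M$ be a set of odd integers $m\le M$. Suppose that for each $\chi$ the sign $w_{m,\chi}(f)$ is the same for all $m\in\mathcal M$. Then there are a squarefree integer $N'$ prime to $N$ and a set of primes $q$ of positive density with the following property. For each such $q$ some non-CM newform $g$ of weight $k$ and level $NN'q$ satisfies $L_K(\frac12,\Sym^mg)\ne0$ for all $m\in\mathcal M$.
\end{thm}

\begin{proof}
Fix $\chi$. By Proposition \ref{prop:parity} and Lemma \ref{lem:step}, for every $Q$ the numbers $s_{m,\chi}(Q)$ with $m\in\mathcal M$ have the same parity. Suppose that they are not all zero. Lemma \ref{lem:cheb} gives an admissible prime, active for $\chi$ alone, at which each of the non-zero Selmer groups has non-zero image. Adding it to $Q$ lowers each positive $s_{m,\chi}$ by one and replaces each zero by one. If the maximum was at least two, it decreases. If the maximum was one, then all the numbers were one and all become zero.

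Treating the two characters in turn, we obtain $Q$ with $s_{m,\chi}(Q)=0$ for all $m\in\mathcal M$ and both $\chi$. Let $N'$ be the product of the primes in $Q$. For any admissible prime $q$ that is active for neither character, the form $g_{Q\cup\{q\}}$ has the required property by Lemma \ref{lem:raise}.
\end{proof}

\begin{cor}\label{cor:A}
Theorem \ref{A} holds.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:A} to the pair $(f,K)$ of Lemma \ref{lem:signs}. For a single $m$ there is no condition on signs, and we may start from any newform of weight $k$ and squarefree level.
\end{proof}

\section{Forcing the local conditions at principal series primes}

In this section and the next we fix $m$ and work under the following assumptions.

\begin{assump}\label{assump}
We have $m\ge3$. The newform $f$ has weight $k\ge4$ and squarefree level $N$ prime to $D$, and $w_{m,1}(f)=w_{m,\eta}(f)=1$.
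\end{assump}

By \eqref{eq:twist} these imply $\eta(N)=(-1)^r$. We take $M=m$, choose the prime $p$ of \S3.2 with $p\equiv1\pmod m$, and write $W_\chi=W_{m,\chi}$.

\begin{defn}
Let $Q$ be a finite set of primes that are split in $K$, congruent to $1$ modulo $p$ and prime to $N$. Let $\mathcal F(Q)$ be the set of newforms $g$ of weight at least $4$ and level $N\prod_{q\in Q}q^2$ such that, for each $q\in Q$, we have $\pi_{g,q}=\Ind(\mu,\mu^{-1})$ with $\mu|_{\Z_q^\times}$ of order $p$.
\end{defn}

No finite component of such a form is invariant under a ramified quadratic twist, so these forms are non-CM. Our goal is to find one with $L_K(\frac12,\Sym^mg)\ne0$.

\subsection{Choosing the local conditions}

Let $a\in\F_p^\times\setminus\{\pm1\}$. A prime $q\nmid NDp$ has \emph{type $a$} if it splits in $K$ and $\rb(\Fr_q)=\diag(a,a^{-1})$ for a suitable decomposition group, which we then fix. Such a prime is congruent to $1$ modulo $p$. The space $X_q=\Hom(\Gamma_{\Q_q},\F_p)$ is a plane, and the cup product on it is alternating and non-degenerate. One line in $X_q$ is unramified and the other $p$ lines are ramified.

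Now let $a$ have order $m$. The eigenvalues of $\Fr_q$ on $W_\chi$ are $a^j$ for odd $j$ with $|j|\le m$. The invariants $W_\chi^0$ thus form a symplectic plane, corresponding to $j=\pm m$, and
$$H^1(\Q_q,W_\chi)=X_q\otimes W_\chi^0 .$$
The Tate pairing is the product of the two alternating forms. Its Lagrangians are the planes $\Lambda\otimes W_\chi^0$ with $\Lambda\subset X_q$ a line, and the planes $X_q\otimes\Lambda'$ with $\Lambda'\subset W^0_\chi$ a line. For a family of lines $\Lambda=(\Lambda_q)_{q\in Q}$ we write $\Sel_\chi(\Lambda)$ for $\Sel(W_\chi,(\Lambda_q\otimes W^0_\chi))$. The unramified line gives the original condition $L_q$.

\begin{lem}\label{lem:lines}
There are a finite set $Q$ of primes of type $a$ and ramified lines $\Lambda_q\subset X_q$ for $q\in Q$ such that $\Sel_1(\Lambda)=\Sel_\eta(\Lambda)=0$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:parity} each $\Sel(W_\chi)$ has even dimension. Lemma \ref{lem:cheb} gives disjoint sets $Q_1$ and $Q_\eta$ of primes of type $a$ such that
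$$\Sel(W_\chi)\longrightarrow\bigoplus_{q\in Q_\chi}L_q$$
is an isomorphism. The target is Lagrangian, so by (PT) dropping the conditions at $Q_\chi$ does not enlarge $\Sel(W_\chi)$. Put $Q=Q_1\cup Q_\eta$, and let $\Lambda^\chi$ be any family that is ramified at $Q_\chi$ and unramified at the rest of $Q$. Then $\Sel_\chi(\Lambda^\chi)=0$.

We now vary the line at a single prime $q$, starting from a family with $\Sel_\chi=0$. If the condition at $q$ is dropped, the Selmer group maps isomorphically onto a Lagrangian that meets $\Lambda_q\otimes W_\chi^0$ trivially. This Lagrangian cannot be of the form $X_q\otimes\Lambda'$, so it equals $\Lambda^*\otimes W^0_\chi$ for some line $\Lambda^*$. Hence $\Sel_\chi$ remains zero when $\Lambda_q$ is replaced by any line other than $\Lambda^*$.

There are $p>2$ ramified lines. We can therefore go through the primes of $Q$ one at a time and replace both $\Lambda^1_q$ and $\Lambda^\eta_q$ by a common ramified line, keeping both Selmer groups zero. At the end the two families agree.
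\end{proof}

\subsection{Realizing the local conditions}

Consider the deformations of $\rb$ with determinant $\kappa$ that are Fontaine-Laffaille at $p$ and unramified outside $Np$. By the proof of Lemma \ref{lem:rigid} they are minimally ramified. By \cite{DFG04} the universal deformation ring is the corresponding Hecke algebra, which is $\Z_p$ by Lemma \ref{lem:p}(c). So the associated Selmer group $\Sel(\ad\rb)$ is zero. Since $\rb$ is odd, the Greenberg-Wiles formula shows that the dual Selmer group in $H^1(\Q,\ad\rb(1))$ is zero as well.

\begin{prop}\label{prop:TW}
There are a non-empty set $Q'$ and a newform $g\in\mathcal F(Q')$ with $L_K(\frac12,\Sym^mg)\ne0$.
\end{prop}

\begin{proof}
At a prime of any type we identify $H^1(\Q_q,\ad\rb)$ with $X_q$ by means of the matrix $\diag(1,-1)$. Take $Q$ and $\Lambda$ from Lemma \ref{lem:lines}, and choose generators $e_q$ of $\Lambda_q$. Let $S^*\subset H^1(\Q,\ad\rb(1))$ be the dual Selmer group with the conditions at $Q$ dropped, and consider the linear form
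$$u(c)=\sum_{q\in Q}\langle e_q,c\rangle_q\qquad(c\in S^*).$$

We first choose the additional prime. Let $b$ be a primitive root modulo $p$. At a prime $q_0$ of type $b$ the unramified classes in $H^1(\Q_{q_0},\ad\rb(1))$ form a line, which pairs non-trivially with every ramified element of $X_{q_0}$. By Lemma \ref{lem:cheb} there are such a prime $q_0\notin Q$ and a ramified $e_{q_0}\in X_{q_0}$ with $\langle e_{q_0},c\rangle_{q_0}=-u(c)$ for all $c\in S^*$. Put $Q'=Q\cup\{q_0\}$. Poitou-Tate duality now gives a class $e\in H^1(\Q,\ad\rb)$ that satisfies the Selmer conditions outside $Q'$, restricts to $e_q$ at each $q\in Q$, and agrees with $e_{q_0}$ on $I_{q_0}$.

Next we construct the lift. Let $\mathcal O=\Z_p[\zeta]$, with $\zeta$ a primitive $p$-th root of unity, and let $\varpi=\zeta-1$. At $q\in Q'$ we allow the lifts $\psi_q\oplus\kappa\psi_q^{-1}$ with $\psi_q|_{I_q}=\zeta^{e_q}$. This condition is smooth over $\mathcal O$, and its tangent space consists of the unramified classes. So the dual Selmer group is unchanged, and it is zero. By Ramakrishna's argument \cite{Ram02} there is a lift $\rho:\Gamma_\Q\to\GL_2(\mathcal O)$ that satisfies all the local conditions. By the modularity theorem of \cite{DFG04} we have $\rho=\rho_g$ for a newform $g$ of weight $k$, and $g\in\mathcal F(Q')$ by Lemma \ref{lem:rigid}.

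Since $\mathcal O/\varpi^2=\F_p[\varpi]/\varpi^2$, we can write $\rho\equiv(1+\varpi e')\rb\pmod{\varpi^2}$ for a cocycle $e'$. The class $e'-e$ is unramified at $Q'$, so it lies in $\Sel(\ad\rb)=0$. Hence for $q\in Q$
$$\psi_q^{\pm m}\equiv1\pm m\varpi e_q\pmod{\varpi^2}.$$

It remains to check the first condition of Proposition \ref{prop:crit}. At $q_0$ we have $H^1(\Q_{q_0},W_\chi)=0$. At $q\in Q$ the module $T_{m,\chi}(g)$ is the sum of the characters $\psi_q^j\kappa^{(1-j)/2}$, and only $j=\pm m$ contribute to cohomology. Note that $\kappa\equiv1\pmod{\varpi^2}$ on $\Gamma_{\Q_q}$. For $j=\pm m$ the obstruction to lifting a class of $X_q$ modulo $\varpi^2$ is therefore its cup product with $\pm me_q$. This vanishes only on $\Lambda_q$. So the image of $H^1(\Q_q,T_{m,\chi}(g))$ lies in $\Lambda_q\otimes W_\chi^0$, and Proposition \ref{prop:crit} applies.
\end{proof}

\section{Removing the auxiliary primes}

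The goal of this section is the following result.

\begin{prop}\label{prop:remove}
Let $q\in Q$, and suppose that $L_K(\frac12,\Sym^mg)\ne0$ for some $g\in\mathcal F(Q)$. Then there is an infinite arithmetic progression of weights, each of which is the weight of some $g'\in\mathcal F(Q\setminus\{q\})$ with $L_K(\frac12,\Sym^mg')\ne0$.
\end{prop}

\subsection{Periods on a definite unitary group}

Let $V$ be the positive definite Hermitian space of dimension $n$ over $K$ that is non-split exactly at the inert primes dividing $N$. It exists because $\eta(N)=(-1)^r$. Put $G=\mathrm U(V)$ and $G'=\mathrm U(r,r)$.

Let $g\in\mathcal F(Q)$ have weight $k$. The base change of $\Sym^m\pi_g$ to $K$ is cuspidal, since the image of $\rho_g|_{\Gamma_K}$ is Zariski dense in $\GL_2$. It defines a simple generic parameter for $G$, and we let $\Pi(g)$ be its global packet. By the endoscopic classification \cite{Mok15,KMSW,CZ}, every member of $\Pi(g)$ is automorphic with multiplicity one, and these members exhaust their near equivalence class. The packet is stable under taking duals. Its local packets are as follows.
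\begin{itemize}
\item At infinity it is the representation $\xi$ of highest weight $\frac{k-2}2(m,m-2,\dots,-m)$.
\item At a split prime $\ell$ it is $\Sym^m\pi_{g,\ell}$.
\item At an inert prime dividing $N$ it is the Steinberg representation.
\item At any other prime it consists of the constituents of an unramified unitary principal series, which is multiplicity free.
\end{itemize}

For a linearly independent $r$-tuple $\mathbf x\in V^r$ let $H_{\mathbf x}\subset G$ be its stabilizer. For an automorphic form $\phi$ on $G$ we put
$$P_{\mathbf x}(\phi)=\int_{H_{\mathbf x}(\Q)\backslash H_{\mathbf x}(\A)}\phi(h)\,dh .$$
Let $\omega$ be the Weil representation of $G(\A)\times G'(\A)$ on the Schwartz space of $V(\A)^r$, formed with trivial splitting characters. The group $G$ acts linearly, and the theta lift of $\phi$ is
$$\Theta(\phi,\varphi)(h')=\int_{G(\Q)\backslash G(\A)}\sum_{\mathbf x\in V^r}(\omega(h')\varphi)(h^{-1}\mathbf x)\,\phi(h)\,dh .$$

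\begin{lem}\label{lem:theta}
Let $\sigma\in\Pi(g)$. Then $\Theta(\sigma)\ne0$ if and only if $L_K(\frac12,\Sym^mg)\neq0$. If some $P_{\mathbf x}$ is non-zero on $\sigma$, then $\Theta(\sigma)\ne0$.
\end{lem}

\begin{proof}
At a split prime an unramified tempered representation of $\GL_n$ has no theta lift to $\GL_{n'}$ for $n'\le n-2$ \cite{Min08}. So the lifts of $\sigma$ to the smaller groups in the Witt tower of $G'$ vanish. In this situation the Rallis inner product formula shows that $\Theta(\sigma)\ne0$ if and only if all local lifts are non-zero and the standard $L$-function is non-zero at $\frac12$ \cite{Yam14,GQT14}. That $L$-function is $L_K(s,\Sym^mg)$.

The local lifts are non-zero at split primes by \cite{Min08}. The lift is non-zero at infinity by \cite{KV78}, because the highest weight has $r$ positive and $r$ negative entries. At a non-split prime $\ell$ the lift to the split space is non-zero exactly when the root number of the local parameter over $K_\ell$ equals the sign of $V_\ell$ \cite[\S4]{GI16}. If $\ell\nmid N$, the parameter is the sum of a representation and its conjugate dual, and both signs are $+1$. If $\ell\mid N$, it is the Steinberg parameter, with root number $(-1)^{n-1}=-1$, and $V_\ell$ is non-split. This proves the first claim.

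By Witt's theorem the Fourier coefficient of $\Theta(\phi,\varphi)$ indexed by the Gram matrix of $\mathbf x$ is
\begin{equation}\label{eq:unfold}
\int_{H_{\mathbf x}(\A)\backslash G(\A)}\varphi(h^{-1}\mathbf x)\,P_{\mathbf x}(h\phi)\,dh .
\end{equation}
The Gram matrix is non-singular, so the orbit of $\mathbf x$ is closed. If $P_{\mathbf x}(\phi)\ne0$, the integral is therefore non-zero for a suitable $\varphi$.
\end{proof}

\subsection{Choosing the test vector at \texorpdfstring{$q$}{q}}

From now on $g$ and $q$ are as in Proposition \ref{prop:remove}, and $k$ is the weight of $g$. Write $\pi_{g,q}=\Ind(\mu,\mu^{-1})$. The $q$-adic valuations of $\mu(q)^{\pm1}q^{(k-1)/2}$ add up to $k-1$. After possibly inverting $\mu$ we may assume that the valuation of $\mu(q)q^{(k-1)/2}$ is less than $k-1$.

Fix a place $\mathfrak q\mid q$ of $K$. A basis of $V_{\mathfrak q}$ identifies $G(\Q_q)$ with $\GL_n(\Q_q)$. It identifies $V^r\otimes\Q_q$ with the space of pairs $(x,y)$ of matrices of sizes $n\times r$ and $r\times n$. The action is $h(x,y)=(hx,yh^{-1})$, and the Gram matrix is $yx$. Let $\Bb$ be the lower triangular Borel subgroup, and let $\Iw$ be the Iwahori subgroup of matrices that are upper triangular modulo $q$. For $b\in\Bb$ put
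$$\beta(b)=\prod_{i=1}^n b_{ii}^{\,n+1-2i}.$$
Fix $\sigma\in\Pi(g)$. Its component $\sigma_q$ is the space of locally constant functions with $\phi_q(bh)=(\mu|\cdot|^{-1/2})(\beta(b))\phi_q(h)$. We regard $\sigma_q\otimes\omega_q$ as the space of compactly supported sections of a line bundle on the set of triples $(\Bb h,x,y)$. Let $\mathcal Y$ be the open set of triples such that the first $r$ rows of $hx$ and the last $r$ columns of $yh^{-1}$ form invertible matrices.

\begin{lem}\label{lem:open}
A non-zero $G(\Q_q)$-invariant and $G'(\Q_q)$-equivariant map from $\sigma_q\otimes\omega_q$ to a smooth representation of $G'(\Q_q)$ is non-zero on some section supported in $\mathcal Y$.
\end{lem}

\begin{proof}
By \cite{Min08} the image has a quotient isomorphic to $\sigma_q=\Ind(\mu^m,\mu^{m-2},\dots,\mu^{-m})$, as a representation of $G'(\Q_q)=\GL_n(\Q_q)$. Let $z(a)=\diag(a1_r,a^{-1}1_r)\in G'(\Q_q)$. For $a\in\Z_q^\times$ this element acts on $\omega_q$ by $\varphi(x,y)\mapsto\varphi(ax,ay)$. Since $1+3+\dots+m=r^2$, the Jacquet module of $\sigma_q$ along the Siegel parabolic has a $z(\Q_q^\times)$-eigenfunctional whose character on $\Z_q^\times$ is $\mu^{2r^2}$. Composing, we obtain a non-zero functional $\mathcal D$ on $\sigma_q\otimes\omega_q$ with this eigencharacter, invariant under $G(\Q_q)$ and under the unipotent radical of the Siegel parabolic. The last invariance shows that $\mathcal D$ is supported on $yx=0$.

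Suppose that the lemma fails. Then $\mathcal D$ is supported on the complement of $\mathcal Y$. By the localization principle \cite[Theorems 6.9 and 6.15]{BZ76}, some orbit of $G(\Q_q)\times z(\Q_q^\times)$ in $\{yx=0\}\setminus\mathcal Y$ carries a non-zero distribution with the same equivariance. By the Bruhat decomposition this orbit contains a triple $(\Bb,x,y)$ in which $\operatorname{im}x\subset\ker y$ are spanned by standard basis vectors. Put $\epsilon_i=1$, $0$ or $-1$ according as the $i$-th basis vector lies in $\operatorname{im}x$, lies in $\ker y$ but not in $\operatorname{im}x$, or does not lie in $\ker y$.

For $a\in\Z_q^\times$ let $t=\diag(a^{\epsilon_i})$, so that $t(x,y)=(ax,ay)$. The compact element $(t,z(a))$ fixes our triple and acts on the fibre over it by $\mu(a)^{c}$, where $c=\sum_i\epsilon_i(n+1-2i)$. The existence of the distribution forces $\mu^{c}=\mu^{2r^2}$ on $\Z_q^\times$. Now $|c|\le2r^2$ and $\mu|_{\Z_q^\times}$ has order $p>4r^2$. Hence $c=2r^2$, which means that $\epsilon_i=1$ for $i\le r$ and $\epsilon_i=-1$ for $i>r$. But then the triple lies in $\mathcal Y$, a contradiction.
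\end{proof}

\begin{lem}\label{lem:vector}
There are a linearly independent $\mathbf x\in V^r$, a basis of $V_{\mathfrak q}$, a vector $\phi=\phi^{q,\infty}\otimes\phi_q\otimes\phi_\infty\in\sigma$ and a regular function $s$ on $\GL_n$ over $\Q_q$ with the following properties.
\begin{enumerate}
\item $P_{\mathbf x}(\phi)\ne0$, the vector $\phi_\infty$ is fixed by $H_{\mathbf x}$, and $\phi_q$ is supported in $\Bb\,\Iw$.
\item $s(bhh_1)=\beta(b)s(h)$ for $b\in\Bb$ and $h_1\in H_{\mathbf x}$, and $s$ has no zero on $\Bb\,\Iw$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemmas \ref{lem:theta} and \ref{lem:open} there are factorizable $\phi$ and $\varphi$ with $\Theta(\phi,\varphi)\ne0$ and $\operatorname{supp}\phi_q\times\operatorname{supp}\varphi_q\subset\mathcal Y$. Since $G'(\Q)$ is dense in $G'(\Q_q)$, this lift is non-zero at a point with trivial $q$-component. After changing $\varphi$ away from $q$ we may assume that it is non-zero at the identity.

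Only linearly independent tuples contribute to $\Theta(\phi,\varphi)(1)$, because $x$ has rank $r$ on the support of $\varphi_q$. So one of the integrals \eqref{eq:unfold} is non-zero. There are thus $\mathbf x$ and $h$ with $\varphi(h^{-1}\mathbf x)\ne0$ and $P_{\mathbf x}(h\phi)\ne0$. We replace $\phi$ by $h\phi$ and average $\phi_\infty$ over $H_{\mathbf x}(\mathbb R)$. Writing $\mathbf x=(x,y)$, we now have $(\Bb h,x,y)\in\mathcal Y$ for every $h$ in the support of $\phi_q$.

For $1\le i\le r$ let $A_i(h)$ be an $i\times i$ minor formed from the first $i$ rows of $hx$, and let $C_i(h)$ be one formed from the last $i$ columns of $yh^{-1}$. Then
$$s=A_rC_r\prod_{i<r}A_i^2C_i^2$$
satisfies the transformation law in (2). At each point of the support of $\phi_q$ some choice of minors makes $s$ non-zero. The right translates of $\Bb\,\Iw$ give a basis of the topology of the flag variety. So $\phi_q$ is a finite sum of functions, each supported in a translate on which some $s$ has no zero. One of the summands has non-zero period. We keep it and change the basis so that the translate becomes $\Bb\,\Iw$.
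\end{proof}

\subsection{Families along the eigencurve}

From now on all coefficients are $q$-adic, and we enlarge the coefficient field when necessary. We normalize class field theory so that $\kappa(t)=t|t|$ on $\Q_q^\times$.

A twist of $g$ by a Dirichlet character of conductor $q$ has $U_q$-eigenvalue $\mu(q)q^{(k-1)/2}$. It defines a point on the cuspidal eigencurve whose tame level is the prime-to-$q$ level of $g$ \cite{CM98,Buz07}. Let $Z$ be the normalization of an irreducible component through this point, and let $z_0\in Z$ lie above it. As $q$ is odd, the weight character has a square root on $Z$, and we use it to twist the family to trivial central character. We obtain a character $\delta:\Q_q^\times\to\mathcal O(Z)^\times$, with $\delta(q)=U_q$, and a family of Hecke eigenvalues that specializes to $g$ at $z_0$. We call $z\in Z$ \emph{classical} if it corresponds to a newform $g_z$ of weight $k_z\ge k$ with $\pi_{g_z,q}=\Ind(\mu_z,\mu_z^{-1})$, where
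$$\delta_z(t)=t^{(k_z-2)/2}\mu_z(t)|t|^{-1/2},$$
and if $\delta_z(q)$ has valuation less than $k_z-1$. The point $z_0$ is classical, with $\mu_{z_0}=\mu$. We recall three standard facts.
\begin{enumerate}[(Z1)]
\item The map $z\mapsto\delta_z|_{\Z_q^\times}$ is open, and its image is the complement of a finite set in a component of the character space of $\Z_q^\times$ \cite{CM98,Che04}.
\item Suppose that $\delta_{z_1}(t)=t^j\mu_1(t)$ on $\Z_q^\times$, with $j\in\Z$ and $\mu_1$ of finite order. Then each affinoid neighbourhood of $z_1$ contains classical points with $\mu_z|_{\Z_q^\times}=\mu_1$ of every weight in some infinite arithmetic progression. This follows from (Z1) and Coleman's classicality theorem \cite{Col97}.
\item At a prime $\ell\ne q$, the inertial type and the rank of the monodromy of $g_z$ are the same for all classical $z$ \cite{Sah17}.
\end{enumerate}
By (Z3) we have $g_z\in\mathcal F(Q)$ if $\mu_z=\mu$ on $\Z_q^\times$, and $g_z\in\mathcal F(Q\setminus\{q\})$ if $\mu_z$ is unramified.

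We now pass to $G$. Choose a neat compact open subgroup $J=\prod_{\ell\ne q}J_\ell$ that fixes the vector $\phi^{q,\infty}$ of Lemma \ref{lem:vector}. Let $\mathbb T$ be the spherical Hecke algebra away from a large finite set of primes. The Satake parameters of $\Pi(g_z)$ are symmetric powers of those of $g_z$. So there is a homomorphism $\lambda:\mathbb T\to\mathcal O(Z)$ whose value $\lambda_z$ at a classical point is the eigensystem of $\Pi(g_z)$. We also put $\tau=\delta\circ\beta$, a character of the diagonal torus.

Let $\mathcal C$ be the space of continuous functions on $G(\Q)\backslash G(\A^\infty)/J$. For a continuous character $\tau'$ of the diagonal torus, let $\mathcal A_{\tau'}$ be the space of locally analytic functions $v$ on $\GL_n(\Q_q)$ that are supported in $\Bb\,\Iw$ and satisfy $v(bh)=\tau'(b)v(h)$. It is stable under right translation by the monoid $\Delta$ generated by $\Iw$ and the diagonal matrices $t$ with $|t_1|\le\dots\le|t_n|$. For a character $\lambda'$ of $\mathbb T$ we put
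$$S(\lambda',\tau')=\Hom_{\Delta}^{\mathrm{cont}}(\mathcal A_{\tau'},\mathcal C[\lambda']).$$
An $\Iw$-equivariant continuous map $\mathcal A_{\tau'}\to\mathcal C$ is the same as an overconvergent automorphic form with coefficients in distributions. It is $\Delta$-equivariant exactly when it is fixed by the Hecke operators $U_t$ defined by this action of $\Delta$. Thus the pairs with $S(\lambda',\tau')\ne0$ are the points of the eigenvariety of $G$ \cite{Che04,Urb11,Han17}. We use three standard facts about it.
\begin{enumerate}[(E1)]
\item Let $R$ be the representation of $\Gamma_K$ attached to a point $(\lambda',\tau')$, normalized so that $R^c\simeq R^\vee(1)$, and suppose that it is absolutely irreducible. Let $\mathbf D$ be its $(\varphi,\Gamma)$-module at $\mathfrak q$ over the Robba ring $\mathcal R$, and put $\delta'_j=\tau'_j\kappa^{r+1-j}$. Then for each $i$ there is a non-zero map $\mathcal R(\delta_1'\cdots\delta_i')\to\bigwedge^i\mathbf D$. Indeed, this holds at the classical points of small slope, which are dense, and it is a closed condition \cite[\S6]{KPX14}.
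\item Let $\tau'$ be locally algebraic of dominant weight $(a_1,\dots,a_n)$. Define $S^{\mathrm{alg}}(\lambda',\tau')$ in the same way, using the locally algebraic functions in $\mathcal A_{\tau'}$. The restriction map $S(\lambda',\tau')\to S^{\mathrm{alg}}(\lambda',\tau')$ is bijective provided that
$$S\big(\lambda',\tau'\cdot(t_i/t_{i+1})^{-(a_i-a_{i+1}+1)}\big)=0\qquad\text{for }1\le i<n .$$
This follows from the locally analytic BGG resolution \cite{Jon11}, \cite[\S3]{Urb11}.
\item Locally on $Z$, the module $S(\lambda,\tau)$ formed over an affinoid algebra is the kernel of a map between finite projective modules, and the formation of this map commutes with base change. This follows from the compactness of $U_t$ for strictly dominant $t$ \cite{Buz07,Han17}.
\end{enumerate}

We do not know that $z_0$ has small slope for $G$. The next lemma replaces that condition. Its proof follows the use of non-critical triangulations in \cite{Che11} and \cite[\S2]{NT21a}.

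\begin{lem}\label{lem:classical}
Let $z$ be a classical point with $\mu_z=\mu$ on $\Z_q^\times$. Then $S(\lambda_z,\tau_z)\to S^{\mathrm{alg}}(\lambda_z,\tau_z)$ is bijective, and the dimension $d$ of these spaces does not depend on $z$.
\end{lem}

\begin{proof}
The slope of $z$ is less than $k_z-1$, so the $q$-adic representation $\rho_{g_z}$ has a triangulation at $q$ with parameters $(\delta_z\kappa,\delta_z^{-1})$. The representation $R$ attached to $\lambda_z$ is the restriction of $T_{m,1}(g_z)[1/q]$, which is absolutely irreducible. Its $(\varphi,\Gamma)$-module $\mathbf D$ has a triangulation with parameters $\delta_j=\delta_z^{\,n+1-2j}\kappa^{r+1-j}$. Hence $\bigwedge^i\mathbf D$ has a filtration whose graded pieces have characters
$$\delta_1\cdots\delta_i\,(\delta_z^2\kappa)^{-c},\qquad 0\le c\le r^2 .$$

Suppose that the $i$-th space in (E2) is non-zero. By (E1) there is a non-zero map from $\mathcal R(\delta_1\cdots\delta_i\,t^{1-k_z})$ to one of these pieces. Such a map exists only if the ratio $t^{1-k_z}(\delta_z^2\kappa)^c$ equals $t^j$ for an integer $j\ge0$. This fails for $c=0$. It also fails for $1\le c\le r^2$, because $\mu^{2c}$ is non-trivial on $\Z_q^\times$. So (E2) gives the first claim.

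The locally $\xi$-algebraic vectors in $\mathcal C[\lambda_z]$, where $\xi$ is the archimedean member of $\Pi(g_z)$, form the space
\begin{equation}\label{eq:lalg}
\bigoplus_{\sigma'\in\Pi(g_z)}(\sigma'^{\,q,\infty})^J\otimes\sigma'_q\otimes\xi .
\end{equation}
We realize $\xi$ on the regular functions on $\GL_n$ that transform under $\Bb$ by $\beta^{(k_z-2)/2}$. Then the locally algebraic functions in $\mathcal A_{\tau_z}$ are the elements of $\sigma'_q\otimes\xi$ supported in $\Bb\,\Iw$. As a $\Delta$-module, the smooth functions with this support are generated by the one that equals $1$ on the integral upper unipotent matrices. A $\Delta$-equivariant map to $\sigma'_q$ is therefore determined by an eigenvector in the Jacquet module of $\sigma'_q$, with a prescribed character. This Jacquet module is multiplicity free, since the characters $\mu_z^j$ are distinct. So every such map is a multiple of the inclusion, and
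$$\dim S^{\mathrm{alg}}(\lambda_z,\tau_z)=\prod_{\ell\ne q}\ \sum_{\sigma'_\ell}\dim(\sigma'_\ell)^{J_\ell},$$
where $\sigma_\ell'$ runs through the local packet. By (Z3) and the description in \S5.1, the direct sum of the members of the local packet is an unramified twist of the Steinberg representation or a full principal series whose inducing character is fixed on units. Its restriction to $J_\ell$ does not depend on $z$.
\end{proof}

\subsection{Interpolating the period}

\begin{proof}[Proof of Proposition \ref{prop:remove}]
The curve $Z$ is smooth and connected. By (E3) the modules $S(\lambda,\tau)$ glue to a locally free sheaf $\mathcal S$ on $Z$. Over a Dedekind domain the kernel of a map of finite projective modules is a direct summand. So the fibre of $\mathcal S$ at any point $z$ injects into $S(\lambda_z,\tau_z)$, with equality at all but finitely many points of each affinoid. By (Z2) and Lemma \ref{lem:classical} the rank of $\mathcal S$ is $d$. Its fibre at $z_0$ is therefore the whole of $S(\lambda_{z_0},\tau_{z_0})\simeq S^{\mathrm{alg}}(\lambda_{z_0},\tau_{z_0})$.

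Take $\mathbf x$, $\phi$ and $s$ from Lemma \ref{lem:vector}, and write $H=H_{\mathbf x}$. We regard $\phi_\infty$ as a regular function on $\GL_n$ and put
$$v=\phi_q\cdot\phi_\infty\cdot\big((\delta/\delta_{z_0})\circ s\big).$$
Since $s$ has no zero on $\Bb\,\Iw$, this is an element of $\mathcal A_\tau$ over every affinoid of $Z$. It is fixed by any compact open subgroup of $H(\Q_q)\cap\Iw$ that fixes $\phi_q$. For a local section $\Phi$ of $\mathcal S$, the function $\Phi(v)$ is thus locally constant on $H(\A^\infty)$, and
$$\mathcal P(\Phi)=\int_{H(\Q)\backslash H(\A^\infty)}\Phi(v)(h)\,dh$$
is a finite sum. This defines a map of sheaves $\mathcal P:\mathcal S\to\mathcal O_Z$.

At a classical point $z$ the function $v_z$ is the product of the locally constant function $\phi_q\cdot(\mu_z/\mu)\circ s$ and the $H$-invariant regular function $\phi_\infty s^{(k_z-k)/2}$. So $\Phi_z(v_z)$ is a locally algebraic vector whose algebraic factor is fixed by $H$. Such a vector and the complex automorphic form that corresponds to it take the same values on $H(\A^\infty)$. Hence $\mathcal P(\Phi)(z)$ is the period $P_{\mathbf x}$ of that automorphic form.

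The map $v'\mapsto\phi^{q,\infty}\otimes v'$ into \eqref{eq:lalg} belongs to $S^{\mathrm{alg}}(\lambda_{z_0},\tau_{z_0})$. It is therefore the value at $z_0$ of a local section $\Phi$, and $\mathcal P(\Phi)(z_0)=P_{\mathbf x}(\phi)\ne0$. So $\mathcal P$ is not the zero map. As $Z$ is a smooth connected curve, $\mathcal P$ vanishes at only finitely many points of each affinoid.

By (Z1) there is a point $z_1\in Z$ at which $\delta_{z_1}(t)=t^j$ on $\Z_q^\times$ for some integer $j$. By (Z2) an affinoid neighbourhood of $z_1$ contains classical points with $\mu_z$ unramified, of every weight in an arithmetic progression. After discarding finitely many weights, $\mathcal P$ is non-zero at all of them. For each such $z$ we have $g_z\in\mathcal F(Q\setminus\{q\})$, and $P_{\mathbf x}$ is non-zero on some member of $\Pi(g_z)$. Lemma \ref{lem:theta} gives $L_K(\frac12,\Sym^mg_z)\ne0$.
\end{proof}

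\begin{thm}\label{thm:B}
Let $m\ge3$ be odd and let $N$ be squarefree, with $m\equiv7\pmod8$ if $N=1$. Let $K$ be an imaginary quadratic field with $(D,N)=1$ and $\eta(N)=(-1)^{(m+1)/2}$. Then for every $k$ in some infinite arithmetic progression there is a newform $g$ of weight $k$ and level $N$ with
$$L(\half,\Sym^mg)\,L(\half,\Sym^mg\otimes\eta)\neq0 .$$
Such fields $K$ exist, so Theorem \ref{B} holds.
\end{thm}

\begin{proof}
If $N>1$, then in every large even weight there are newforms of level $N$ with either product of Atkin-Lehner signs \cite{Mar18}. By the local factors in \S2 one of them, say $f$, has $w_{m,1}(f)=1$. If $N=1$, then $4\mid r$, and every newform $f$ of level one has $w_{m,1}(f)=1$. In both cases \eqref{eq:twist} gives $w_{m,\eta}(f)=1$, so Assumptions \ref{assump} hold. Proposition \ref{prop:TW} provides a form in $\mathcal F(Q')$ with non-zero central value, where $Q'$ is not empty. We apply Proposition \ref{prop:remove} to each prime of $Q'$ in turn. The last application gives the theorem.
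\end{proof}

\appendix

\section{Lemmas}

In the first lemma we use the notation of \S3.2 and put $\overline\Gamma=\GL_2(\F_p)\times\{\pm1\}$.

\begin{lem}\label{lem:cheb}
Let $W_1,\dots,W_t$ be distinct modules among the $W_{m,\chi}$ and $\ad\rb(1)$. Let $S_i\subset H^1(\Q,W_i)$ be finite subspaces, let $\gamma\in\overline\Gamma$, and let $u_i:S_i\to W_i/(\gamma-1)W_i$ be linear maps. Then a set of primes $q$ of positive density have a Frobenius element that maps to $\gamma$ and satisfies $c(\Fr_q)=u_i(c)$ for all $i$ and all $c\in S_i$.
\end{lem}

\begin{proof}
The $W_i$ are absolutely irreducible and pairwise non-isomorphic. The centre of $\GL_2(\F_p)$ acts on each of them by a non-trivial character, so $H^1(\overline\Gamma,W_i)=0$. Let $F$ be the field cut out by $(\rb,\eta)$. Evaluation of cocycles gives a $\overline\Gamma$-equivariant homomorphism
$$\Gamma_F\longrightarrow\bigoplus_i S_i^\vee\otimes W_i .$$
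Its image has the form $\bigoplus_iS_i'\otimes W_i$ with $S_i'\subset S_i^\vee$. Restriction to $\Gamma_F$ is injective on $S_i$, so $S_i'=S_i^\vee$. We can therefore multiply any lift of $\gamma$ by an element of $\Gamma_F$ so that all the cocycles take the required values on it. The Chebotarev density theorem finishes the proof.
\end{proof}

\begin{lem}\label{lem:exist}
Let $k\ge4$ be even, let $\Sigma$ be a finite set of primes, and for $\ell\in\Sigma$ let $\pi_\ell$ be a square-integrable representation of $\mathrm{PGL}_2(\Q_\ell)$. There is a non-CM newform of weight $k$ with these components whose level is squarefree away from $\Sigma$.
\end{lem}

\begin{proof}
Add one or two primes with Steinberg components to $\Sigma$, so that $|\Sigma|$ is odd. This excludes CM forms. Let $B$ be the definite quaternion algebra ramified at $\Sigma$, and let $G_B=B^\times/\Q^\times$. The group $C=G_B(\mathbb R)\times\prod_{\ell\in\Sigma}G_B(\Q_\ell)$ is compact. Let $J$ be the group of units of a maximal order away from $\Sigma$. Then $C$ has finitely many orbits on $G_B(\Q)\backslash G_B(\A)/J$, with finite stabilizers.

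The non-trivial elements of these stabilizers generate finitely many quadratic fields. For each field choose a large inert prime, and replace $J$ there by an Iwahori subgroup. The action of $C$ then becomes free, so every irreducible representation of $C$ occurs in the space of automorphic forms of this level. Since $k\ge4$, the automorphic representations of weight $k$ are not characters, and the Jacquet-Langlands correspondence gives the newform.
\end{proof}

\begin{lem}\label{lem:signs}
Let $k\ge4$ be even and let $M\ge1$. There are a non-CM newform $f$ of weight $k$ and a field $K$ of discriminant prime to its level such that, for each $\chi$, the sign $w_{m,\chi}(f)$ is the same for all odd $m\le M$.
\end{lem}

\begin{proof}
We may assume that $M$ is odd. If a local parameter of trivial determinant is induced from a character $\theta$ of a quadratic extension, then its $m$-th symmetric power is $\bigoplus_j\Ind\theta^j$, with $j$ odd and $1\le j\le m$. We use two kinds of supercuspidal components.

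First, at one odd prime $\ell_0>M$ we take a character $\theta$ of conductor exponent two of a ramified quadratic extension. Then $\Ind\theta^j$ has conductor $\ell_0^3$ for all odd $j\le M$.

Second, for odd $a$ with $3\le a\le M+2$ we choose distinct odd primes $\ell_a\equiv-1\pmod a$ different from $\ell_0$. On the unramified quadratic extension of $\Q_{\ell_a}$ let $\theta$ be the product of the unramified quadratic character and a tame character of order $a$ trivial on $\Q_{\ell_a}^\times$. If $a\mid j$, then $\Ind\theta^j$ is unramified and has root number $1$. Otherwise it has conductor $\ell_a^2$ and root number $-1$. As functions of $j\in\{3,5,\dots,M\}$ these root numbers generate the group of all sign functions. Indeed, $a=M+2$ gives the constant $-1$, and after multiplication by it the others form a triangular system.

Let $f$ be given by Lemma \ref{lem:exist}, with the component above at $\ell_0$ and those at a subset of the primes $\ell_a$. The Steinberg primes contribute to $w_{m,1}(f)$ a factor independent of $m$. For $j\ge3$ the ratio $w_{j,1}(f)/w_{j-2,1}(f)$ is therefore the product of the root numbers of $\Ind\theta^j$ at infinity and at the supercuspidal primes. We choose the subset so that all these ratios are $1$.

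Finally, choose $K$ with discriminant prime to the level and with $\ell_0$ inert. The exponent of $\ell_0$ in $C_m$ is $3r$, the exponents of the $\ell_a$ are even, and those of the Steinberg primes are odd. So $(-1)^r\eta(C_m)$ is independent of $m$, and \eqref{eq:twist} shows that $w_{m,\eta}(f)$ is too.
\end{proof}

\end{document}
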